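\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools,enumitem,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\QQ}{\mathbb{H}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\pd}{\partial}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
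\numberwithin{equation}{section}

\title{Stable Blowup for Massive Yang-Mills Fields in Three Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Cauchy problem for the Yang-Mills equation with a mass term on $(1+3)$-dimensional Minkowski space. If the mass is absent, or is generated by a Higgs field, then smooth solutions are global by a theorem of Eardley and Moncrief. We prove that global regularity fails for every positive mass and every non-abelian compact gauge group, already for compactly supported data of arbitrarily small energy. For the group $SU(2)$, blowup occurs for an open set of data without any symmetry. The singularity forms at a single point and has an explicit self-similar profile. The proof is carried out in \emph{hyperboloidal similarity coordinates} and controls the solution past the blowup time, in regions that approach the future light cone of the singularity.
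\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We show that a mass term destroys the global regularity of Yang-Mills fields in the physical dimension, and we describe the resulting singularity for an open set of initial data.

\subsection{Motivation and related research}
Let $\mathfrak g$ be the Lie algebra of a compact Lie group, equipped with an invariant inner product. We consider one-forms $A_\mu:\RR^{1,3}\to\mathfrak g$ with curvature $F_{\mu\nu}=\pd_\mu A_\nu-\pd_\nu A_\mu+[A_\mu,A_\nu]$. Greek indices run from $0$ to $3$, Latin indices run from $1$ to $3$, and the metric has signature $(-,+,+,+)$. For $m>0$, the Lagrangian $-\frac14\langle F_{\mu\nu},F^{\mu\nu}\rangle-\frac{m^2}{2}\langle A_\mu,A^\mu\rangle$ leads to the \emph{massive Yang-Mills equation}
\begin{equation}\label{MYM}
\pd^\mu F_{\mu\nu}+[A^\mu,F_{\mu\nu}]=m^2A_\nu\,,
\end{equation}
the non-abelian version of Proca's equation. With $E_i=F_{0i}$, it conserves the positive definite energy
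\begin{equation}\label{energy}
\frac12\int_{\RR^3}\Big(\sum_i|E_i|^2+\sum_{i<j}|F_{ij}|^2+m^2\sum_\mu|A_\mu|^2\Big)\dd x\,.
\end{equation}
The covariant divergence of Eq.~\eqref{MYM} gives $\pd^\mu A_\mu=0$. Hence every solution satisfies the semilinear wave equation
\begin{equation}\label{waveA}
\Box A_\nu+\mathcal Y_\nu(A)=m^2A_\nu\,,\qquad
\mathcal Y_\nu(A)=2[A^\mu,\pd_\mu A_\nu]-[A^\mu,\pd_\nu A_\mu]+[A^\mu,[A_\mu,A_\nu]]\,,
\end{equation}
where $\Box=-\pd_t^2+\Delta$. The Cauchy data are $(A_i,E_i)$ at $t=0$, and they are unconstrained. The component $\nu=0$ of Eq.~\eqref{MYM} is the Gauss law
\begin{equation}\label{Gauss}
m^2A_0=-\pd_iE_i-[A_i,E_i]\,,
\end{equation}
which determines $A_0$. The time derivatives of $A$ are then determined by $E_i=F_{0i}$ and $\pd^\mu A_\mu=0$. In particular, smooth solutions are unique and obey finite speed of propagation. The question we address is whether they exist for all time.

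\medskip
For $m=0$ the answer is affirmative. D.~Eardley and V.~Moncrief \cite{EM} proved global regularity for arbitrarily large data, and S.~Klainerman and M.~Machedon \cite{KM} extended this to the energy space. The theorem in \cite{EM} also covers the Yang-Mills-Higgs system, in which the vector fields acquire their mass from a scalar field. Blowup for the massless equation needs at least four space dimensions, see \cite{KST,RR} for the critical case and \cite{CST,D14,DO1} for the supercritical case.

The mass term in Eq.~\eqref{waveA} is linear, of order zero, and has the favourable sign. However, the proofs for $m=0$ depend on the freedom to choose a gauge, and the mass term removes this freedom. In the quantum theory it is well known that the longitudinal part of a massive non-abelian field becomes strongly coupled at short distances \cite{VK,CLT}. That part is described by a sigma model with values in the gauge group \cite{KG,AB}. N.~Turok and J.~Zadrozny \cite{TZ} observed in a cosmological context that small gauged textures collapse like ungauged ones. These works provide the heuristic picture behind our result. To the best of our knowledge, neither global regularity nor blowup has been proved for large solutions of Eq.~\eqref{MYM}. The breakdown reported for self-interacting Proca fields \cite{CHWB} is a loss of hyperbolicity, which cannot happen for Eq.~\eqref{waveA}.

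\medskip
The sigma model for $SU(2)\cong\Sph^3$ is the wave maps equation, which is energy supercritical in three space dimensions. J.~Shatah \cite{Sh} constructed a self-similar blowup solution, and N.~Turok and D.~Spergel \cite{TS} found it in closed form. Its stability under corotational perturbations was established in \cite{D11,CDX}. M.~Weissenbacher, H.~Koch and R.~Donninger \cite{WKD} proved mode stability without symmetry, and R.~Donninger and F.~Moscatelli \cite{DM} recently proved nonlinear stability without symmetry. These are the results closest to ours. They concern the uncoupled wave maps equation.

Our method comes from the work of R.~Donninger and M.~Ostermann \cite{DO1} on the equivariant Yang-Mills equation in high dimensions. It is based on the \emph{hyperboloidal similarity coordinates} of P.~Biernat, R.~Donninger and B.~Sch\"orkhuber \cite{BDS}. In these coordinates, self-similar blowup becomes an equilibrium of an autonomous evolution whose time slices extend far outside the backward light cone. See \cite{DO2,KK} for later work on the exterior of a singularity. We adapt this approach to a coupled system without symmetry, for which the blowup profile is not an exact solution.

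\subsection{Statement of the main result}
We identify $\mathfrak{su}(2)$ and $\RR^3$ with the imaginary quaternions $\Im\QQ$, with basis $\mathbf i_1,\mathbf i_2,\mathbf i_3$, and $SU(2)$ with the unit sphere $\Sph^3\subset\QQ$. Put $\tau=1-t$, $r=|x|$ and $n=x/r$. The wave map of \cite{Sh,TS} is
\begin{equation}\label{Ustar}
U_*(t,x)=\frac{(\tau+x)^2}{\tau^2+r^2}=\cos\psi_*+n\sin\psi_*\,,\qquad \psi_*=2\arg(\tau+\mathrm ir)\,.
\end{equation}
It is smooth away from $(t,x)=(1,0)$. Our blowup profile is the flat connection
\[
A^*_\mu=U_*^{-1}\pd_\mu U_*\,.
\]
It is homogeneous of degree $-1$ about $(1,0)$. Since $(\pd_t\psi_*)^2+(\pd_r\psi_*)^2=4/(\tau^2+r^2)$, we have $|A^*|\simeq(|\tau|+r)^{-1}$.

Next, we fix reference data. Let $\chi$ be smooth with $\chi=1$ on $[0,4]$ and $\chi=0$ on $[5,\infty)$. Set
\[
\psi_0(r)=\pi+\chi(r)(2\arctan r-\pi)\,,\qquad U_0=\cos\psi_0+n\sin\psi_0\,,\qquad
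\sigma(r)=\int_r^\infty\frac{2r'\chi(r')}{1+r'^2}\dd r'\,,
\]
and
\[
\bar A_i=U_0^{-1}\pd_iU_0\,,\qquad \bar E_i=\sigma\,U_0^{-1}\mathbf i_iU_0\,.
\]
These fields are smooth and vanish for $r\geq5$. By scaling it is enough to consider small masses.

\begin{theorem}\label{main}
Let $\mathfrak g=\mathfrak{su}(2)$, $0<\kappa<1$ and $T_1\geq3$. There are $K\in\mathbb N$ and positive constants $\delta_0,\omega,d_0,C$ such that the following holds. Let $m>0$ and let $f_i,g_i:\RR^3\to\mathfrak{su}(2)$ be smooth with
\[
\delta\coloneqq m^2+\|f\|_{H^K(\RR^3)}+\|g\|_{H^K(\RR^3)}\leq\delta_0\,.
\]
Then there are a point $(T,x_0)$, a Lorentz boost $\Lambda$ and $p\in\Sph^3$, with
\[
|T-1|+|x_0|+|\Lambda-\mathrm I|+|p-1|\leq C\delta\,,
\]
that have the following properties.
\begin{enumerate}[itemsep=.5em,topsep=.5em]
\item Eq.~\eqref{MYM} with the data $A_i=\bar A_i+f_i$, $E_i=m^2(\bar E_i+g_i)$ at $t=0$ has a unique smooth solution in
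\[
\Omega=\big\{(t,x)\in\RR^{1,3}\mid 0\leq t\leq T_1,\ t<T+\kappa|x-x_0|\big\}\,.
\]
\item Let $\gamma(X)=(T,x_0)+\Lambda(X-(1,0))$, let $\gamma_*A^*$ be the pullback of $A^*$ by $\gamma^{-1}$, and put $d=|t-T|+|x-x_0|$. At all points of $\Omega$ with $d\leq d_0$ we have
\[
\big|A-p(\gamma_*A^*)p^{-1}\big|\leq C\delta\,d^{-1+\omega}\,,\qquad |F|\leq C\delta\,|\log d|\,.
\]
In particular, $|A|\simeq d^{-1}$ there, and the solution blows up at $(T,x_0)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $m>0$ and let $\mathfrak g$ be the Lie algebra of a compact Lie group. All smooth compactly supported data for Eq.~\eqref{MYM} have global smooth solutions if and only if $\mathfrak g$ is abelian. If $\mathfrak g$ is not abelian, there are such data of arbitrarily small energy that blow up in arbitrarily short time. If $\mathfrak g=\mathfrak{su}(2)$, these data can be chosen so that all smooth data in an $H^K\times H^K$-neighbourhood blow up as well.
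\end{corollary}

\begin{remark}
The singularity is not a gauge artefact. Eq.~\eqref{MYM} has no gauge freedom, and the energy density in \eqref{energy} grows like $m^2d^{-2}$. The curvature grows at most logarithmically, so the blowup is carried by the longitudinal part of the field.
\end{remark}

\begin{remark}
The region $\Omega$ contains $[0,T]\times\RR^3$ except for the point $(T,x_0)$. As $\kappa\to1$ and $T_1\to\infty$ it exhausts the part of $\{t\geq0\}$ outside the future light cone of that point. The constant $\delta_0$ depends on $\kappa$ and $T_1$.
\end{remark}

\begin{remark}
We make no claim about the continuation into the future light cone, nor about stability for gauge algebras other than $\mathfrak{su}(2)$. Apart from textbook material, the only external input is the mode stability theorem of \cite{WKD}, which is stated as Theorem~\ref{WKD} below.
\end{remark}

\subsection{Notation and coordinate systems}
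The open ball of radius $R$ about $0\in\RR^3$ is $\BB_R$. We write $\pd W$ for the collection of all first derivatives of $W$ in $(t,x)$, and $\pd^lW$ for those of order $l$. Implicit constants may depend on $\kappa$, $T_1$ and the number of derivatives, but never on $m$ or $\delta$. Hyperboloidal similarity coordinates are given by
\[
(t,x)=\eta(s,y)=\big(1+\ee^{-s}h(y),\,\ee^{-s}y\big)\,,\qquad h(y)=\sqrt{2+|y|^2}-2\,.
\]
We fix $R>\frac12$ so large that $\kappa'\coloneqq h(R)/R>\kappa$, and we put
\[
\Sigma_s=\eta\big(\{s\}\times\overline{\BB_R}\big)\,,\qquad \mathcal X_s=\bigcup_{s'\geq s}\Sigma_{s'}\,,\qquad
\HH^k=H^k(\BB_R)\times H^{k-1}(\BB_R)\,.
\]
The functions in $\HH^k$ take values in a finite dimensional space that will be clear from the context. The norm of $\HH^k$ is $\|\,.\,\|_k$. The geometric facts we need are collected in Appendix~\ref{app}. We freely use the classical theory of semilinear wave equations with data on spacelike hypersurfaces, that is, local existence, uniqueness in domains of dependence, persistence of regularity and Cauchy stability, see \cite[Chapter~6]{Ho}.

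\subsection{Strategy of the proof}
We write $A=U^{-1}\pd U+U^{-1}BU$ with $U$ taking values in $\Sph^3$ and $B$ in Lorenz gauge. Then $U$ is a wave map coupled to $B$, and $B$ is a Yang-Mills field driven by $m^2\pd U\,U^{-1}$. In similarity variables this source carries the factor $m^2\ee^{-2s}$. So we perturb around $(U,B)=(U_*,0)$.
\begin{itemize}[itemsep=.5em,topsep=.5em]
\item\textbf{\emph{The free evolution.}} In \cite{DO1}, higher derivatives are controlled by vector fields whose commutator with the evolution produces damping, and radial waves are reduced to one dimension by descent. Without symmetry we commute with the translations of Minkowski space, as in \cite{DO2}. The free evolution turns out to be bounded on $\HH^k$, so the rescaled gauge field decays like $\ee^{-s}$.
\item\textbf{\emph{The linearized evolution.}} The linearization at $U_*$ contains first order terms, which are not compact. For large $k$ the damping dominates them, a mechanism also used in \cite{MRRS}, and the semigroup is quasi-compact. Its unstable subspace is determined inside the light cone. It is spanned by $13$ symmetry modes.
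\item\textbf{\emph{The nonlinear evolution.}} We solve the coupled system with a correction term that suppresses these modes. The physical data are evolved to an initial hyperboloid. We then move the resulting solution by a symmetry, chosen so that the correction vanishes.
\end{itemize}

\section{Linear waves in hyperboloidal similarity coordinates}
In this section we study systems
\begin{equation}\label{lin}
\Box W+\mathcal A^\mu\pd_\mu W=0\,,
\end{equation}
where the matrices $\mathcal A^\mu$ are smooth away from $(1,0)$ and homogeneous of degree $-1$ about this point. We will need $\mathcal A=0$ and $\mathcal A=\ad A^*$. To a function $W$ we associate
\[
\mathbf W(s)=\big(W\circ\eta,\ \pd_s(W\circ\eta)\big)(s,\,.\,)\,.
\]
By \eqref{chain2} and \eqref{box}, Eq.~\eqref{lin} is an autonomous first order system for $\mathbf W$. The region $\mathcal X_0$ lies in the domain of dependence of $\Sigma_0$. Hence any data in $C^\infty(\overline{\BB_R})^2$ launch a unique smooth solution on $\mathcal X_0$.

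\subsection{Energy estimates}
The hyperboloid $\Sigma_s$ is part of the graph $t=H_s(x)$, see \eqref{Hs}. The energy flux through it is
\begin{equation}\label{flux}
\mathcal F[W](s)=\int_{|x|\leq\ee^{-s}R}\big(|\pd_tW|^2+|\nabla W|^2+2\pd_iH_s\langle\pd_tW,\pd_iW\rangle\big)\dd x
\simeq\ee^{-3s}\|(\pd W)\circ\eta\|_{L^2}^2\,.
\end{equation}
Here and below, $L^2$-norms are taken in $y\in\BB_R$ at fixed $s$. We define
\[
\mathcal E_0(s)=\|W\circ\eta\|_{L^2}^2\,,\qquad
\mathcal E_l(s)=\ee^{(3-2l)s}\sum_{|\alpha|=l-1}\mathcal F[\pd^\alpha W](s)\simeq\ee^{-2ls}\|(\pd^lW)\circ\eta\|_{L^2}^2\,,\quad l\geq1\,.
\]

\begin{lemma}\label{energylemma}
Let $W$ be a smooth solution of Eq.~\eqref{lin} on $\mathcal X_0$.
\begin{enumerate}
\item For $k\geq1$ we have $\mathcal E_0(s)+\dots+\mathcal E_k(s)\simeq\|\mathbf W(s)\|_k^2$, uniformly in $s$.
\item There are constants $C_0$, independent of $l$, and $C_l$ such that for $l\geq1$
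\begin{equation}\label{damp}
\mathcal E_l'\leq(3-2l+C_0)\,\mathcal E_l+C_l\,\mathcal E_l^{1/2}(\mathcal E_1+\dots+\mathcal E_{l-1})^{1/2}\,.
\end{equation}
If $\mathcal A=0$, then $C_0=C_l=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bound ``$\gtrsim$'' follows from \eqref{chain1}. Conversely, by \eqref{chain2}, the function $\ee^{-ls}(\pd^lW)\circ\eta$ is obtained from $W\circ\eta$ by differential operators of order $l$ in $(s,y)$ with smooth coefficients that depend on $y$ only. By \eqref{box}, the equation eliminates all $s$-derivatives of order two or higher. This gives ``$\lesssim$''.

(2) We integrate the identity
\[
\pd_t\big(|\pd_tW|^2+|\nabla W|^2\big)-2\pd_i\langle\pd_tW,\pd_iW\rangle=-2\langle\pd_tW,\Box W\rangle
\]
over the region between two hyperboloids. The lateral boundary is the spacelike surface $t=1+\kappa'|x|$. It lies to the future of the region, so its flux has a good sign. As the Jacobian of $\eta$ is of size $\ee^{-4s}$, every smooth $W$ satisfies
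\[
\mathcal F[W]'\lesssim\ee^{-4s}\|(\pd W)\circ\eta\|_{L^2}\|(\Box W)\circ\eta\|_{L^2}\,.
\]
We apply this to $\pd^\alpha W$ with $|\alpha|=l-1$. By homogeneity, $|\pd^\beta\mathcal A|\lesssim_\beta\ee^{(1+|\beta|)s}$ on $\Sigma_s$. Thus
\[
|\Box\pd^\alpha W|\leq C\ee^s|\pd\pd^\alpha W|+C_l\sum_{j=1}^{l-1}\ee^{(l+1-j)s}|\pd^jW|
\]
on $\Sigma_s$, where $C$ does not depend on $l$. Summing over $\alpha$ and using \eqref{flux} yields \eqref{damp}.
\end{proof}

\subsection{Control of the linear evolution}
\begin{proposition}\label{semigroup}
For each $k\geq1$, the solution map $\mathbf W(0)\mapsto\mathbf W(s)$ extends to a strongly continuous semigroup $\bS_{\mathcal A}(s)$ on $\HH^k$, with the following properties.
\begin{enumerate}
\item If $k\geq2$, the free evolution $\bS_0$ satisfies $\|\bS_0(s)\bff\|_k\lesssim\|\bff\|_k$ for all $s\geq0$.
\item For all sufficiently large $k$ there are $s_1>0$ and an operator $\mathbf K$ of finite rank such that $\|\bS_{\mathcal A}(s_1)-\mathbf K\|\leq\frac12$ on $\HH^k$.
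\item If $\bff\in C^\infty(\overline{\BB_R})^2$ vanishes on $\BB_{1/2}$, then $\|\bS_{\mathcal A}(s)\bff\|_k\lesssim_{N,\bff}\ee^{-Ns}$ for every $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{chain1} we have $(\mathcal E_0^{1/2})'\lesssim\mathcal E_1^{1/2}$. Together with Lemma~\ref{energylemma} and Gr\"onwall's inequality, this gives $\|\mathbf W(s)\|_k\lesssim\ee^{c_ks}\|\mathbf W(0)\|_k$ for some $c_k$. The semigroup is obtained by density.

(1) Let $\|\bff\|_k=1$. By \eqref{damp}, $\mathcal E_l\lesssim\ee^{-s}$ for $2\leq l\leq k$. Hence
\[
\|\pd_s((\pd W)\circ\eta)\|_{L^2}\lesssim\ee^s\mathcal E_2^{1/2}\lesssim\ee^{s/2}\,.
\]
Integration in $s$ gives $\mathcal E_1\lesssim\ee^{-s}$, and another integration gives $\mathcal E_0\lesssim1$.

(2) If $2k\geq C_0+8$, then \eqref{damp} implies $\mathcal E_k'\leq-4\mathcal E_k+C\|\mathbf W\|_{k-1}^2$. Therefore
\[
\|\bS_{\mathcal A}(s)\bff\|_k\leq C\ee^{-2s}\|\bff\|_k+C(s)\|\bff\|_{k-1}\,.
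\]
We conclude in the usual way for inequalities of this type, cf.~\cite{He}. Choose $s_1$ with $C\ee^{-2s_1}\leq\frac14$. Since $\HH^k$ embeds compactly into $\HH^{k-1}$, there is an orthogonal projection $\mathbf Q$ of finite rank with $C(s_1)\|(\bI-\mathbf Q)\bff\|_{k-1}\leq\frac14\|\bff\|_k$. Take $\mathbf K=\bS_{\mathcal A}(s_1)\mathbf Q$.

(3) Put $\varepsilon=\ee^{-s}(R+h(R))$ and let $s$ be large. On $\Sigma_s$ we have $t+|x|\leq1+\varepsilon$. On $\Sigma_0$ we have $t+|x|=1+|y|+h(y)\geq\frac12+|y|$ for $|y|\geq\frac12$. So the causal past of $\Sigma_s$ meets $\Sigma_0$ only where $|y|\leq\frac12+\varepsilon$. Let $\chi_\varepsilon$ be a radial cutoff at scale $\varepsilon$ that equals $1$ on $\BB_{1/2+2\varepsilon}$ and is supported in $\BB_{1/2+3\varepsilon}$. By finite speed of propagation, $\bS_{\mathcal A}(s)\bff=\bS_{\mathcal A}(s)(\chi_\varepsilon\bff)$. Since $\bff$ vanishes to infinite order at $|y|=\frac12$, the norm $\|\chi_\varepsilon\bff\|_k$ is smaller than any power of $\varepsilon$. The claim follows from the exponential bound on the semigroup.
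\end{proof}

\section{Hyperboloidal formulation of the massive Yang-Mills equation}
From now on $\mathfrak g=\mathfrak{su}(2)$. We separate the longitudinal part of $A$ by the Stueckelberg substitution \cite{KG},
\begin{equation}\label{Stueck}
A_\mu=U^{-1}\pd_\mu U+U^{-1}B_\mu U\,,
\end{equation}
with $U$ valued in $\Sph^3$ and $B_\mu$ valued in $\Im\QQ$. For these fields we consider the system
\begin{equation}\label{red}
\begin{aligned}
\pd^\mu(U^{-1}\pd_\mu U)+[U^{-1}B^\mu U,\,U^{-1}\pd_\mu U]&=0\,,\\
\Box B_\nu+\mathcal Y_\nu(B)&=m^2(\pd_\nu U\,U^{-1}+B_\nu)\,.
\end{aligned}
\end{equation}
For $B=0$ the first line is the wave maps equation, because
\begin{equation}\label{extr}
U\,\pd^\mu(U^{-1}\pd_\mu U)=\Box U+\langle\pd^\mu U,\pd_\mu U\rangle U\,.
\end{equation}

\begin{lemma}\label{reduction}
Let $(U,B)$ be a smooth solution of \eqref{red} in a region $\Omega$ as in Theorem~\ref{main}, and define $A$ by \eqref{Stueck}. Suppose that at $t=0$ we have $\pd^\mu B_\mu=0$ and $A$ satisfies \eqref{Gauss}. Then $A$ solves Eq.~\eqref{MYM} in $\Omega$, and its curvature is $U^{-1}F[B]U$.
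\end{lemma}

\begin{proof}
Put $D_\mu=\pd_\mu+[B_\mu,\,.\,]$, $\Gamma=\pd^\mu B_\mu$ and $J_\nu=UA_\nu U^{-1}=\pd_\nu U\,U^{-1}+B_\nu$. Expanding the curvature gives $\Box B_\nu+\mathcal Y_\nu(B)=D^\mu F_{\mu\nu}[B]+D_\nu\Gamma$. We conjugate the first line of \eqref{red} with $U$ and use $U\pd^\mu(U^{-1}\pd_\mu U)U^{-1}=\pd^\mu(\pd_\mu U\,U^{-1})$. The system becomes
\[
D^\nu J_\nu=\Gamma\,,\qquad D^\mu F_{\mu\nu}[B]+D_\nu\Gamma=m^2J_\nu\,.
\]
Since $A$ is a gauge transform of $B$, we have $F[A]=U^{-1}F[B]U$, and Eq.~\eqref{MYM} is equivalent to $D^\mu F_{\mu\nu}[B]=m^2J_\nu$. By \eqref{Gauss}, the component $\nu=0$ of this equation holds at $t=0$. Thus $\Gamma=D_0\Gamma=0$ at $t=0$. The identity $D^\nu D^\mu F_{\mu\nu}[B]=0$ gives $D^\nu D_\nu\Gamma=m^2\Gamma$. Hence $\Gamma=0$ in $\Omega$.
\end{proof}

The system \eqref{red} is invariant under
\begin{equation}\label{symm}
(U,B)\mapsto\big(p_1(U\circ\gamma)p_2,\ p_1(\gamma^*B)p_1^{-1}\big)
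\end{equation}
for Poincar\'e transformations $\gamma$ and $p_1,p_2\in\Sph^3$. Under this map, $A$ goes to $p_2^{-1}(\gamma^*A)p_2$.

Let $\bar U$ be a smooth wave map and put $j_\mu=\bar U^{-1}\pd_\mu\bar U$, so that $\pd^\mu j_\mu=0$. We write $U=\bar U\ee^w$ with $w\in\Im\QQ$ and $|w|<1$. Then
\begin{equation}\label{MC}
U^{-1}\pd_\mu U=\ee^{-\ad w}j_\mu+M(w)\pd_\mu w\,,\qquad M(w)=\frac{1-\ee^{-\ad w}}{\ad w}\,,
\end{equation}
and $M(w)$ is invertible. The system \eqref{red} takes the form
\begin{equation}\label{pert}
\begin{aligned}
\Box w+[j^\mu,\pd_\mu w]&=Q_1(\pd w,\pd w)+Q_2(j,\pd w)+Q_3(B,j)+Q_4(B,\pd w)\,,\\
\Box B&=-\mathcal Y(B)+m^2\big(Q_5j+Q_6\pd w+B\big)\,.
\end{aligned}
\end{equation}
Here $Q_1,\dots,Q_4$ are bilinear and $Q_5,Q_6$ are linear. They depend smoothly on $(\bar U,w)$, and $Q_2$ vanishes for $w=0$.

Now take $\bar U=U_*$. Then $U_*\circ\eta$ and $\ee^{-s}j\circ\eta$ are smooth functions of $y$ alone. We introduce the variables
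\[
\Phi(s)=\mathbf w(s)\,,\qquad\Psi(s)=\ee^{-s}\mathbf B(s)\,.
\]
Let $\bS=\bS_{\ad A^*}$, and denote the generators of $\bS$ and $\bS_0$ by $\bL$ and $\bL_0$. Each of $j$, $\pd w$ and $B$ contributes one factor $\ee^s$, and $\pd B$ contributes $\ee^{2s}$. By \eqref{box}, the system \eqref{pert} is equivalent to
\begin{equation}\label{HSC}
\begin{aligned}
\pd_s\Phi&=\bL\Phi+\bN_1(\Phi,\Psi)\,,\\
\pd_s\Psi&=(\bL_0-\bI)\Psi+\bN_2(\Psi)+m^2\ee^{-2s}\bN_3(\Phi,\Psi)\,.
\end{aligned}
\end{equation}
The first components of the $\bN_i$ vanish. Their second components are smooth functions of $y$ and of $\Phi_1,\nabla\Phi_1,\Phi_2,\Psi_1,\nabla\Psi_1,\Psi_2$. They do not depend on $s$ or $m$.

\section{Spectral analysis of the linearized evolution}
In this section we complexify $\HH^k$. We fix $k\geq4$ so large that part (2) of Proposition~\ref{semigroup} holds for $\bS$ on $\HH^{k'}$ for all $k'\geq k$. That statement says that $\bS$ is quasi-compact. By \cite[V.3.5 and V.3.7]{EN}, the spectrum of the generator of a quasi-compact semigroup meets $\{\Re\lambda\geq0\}$ in finitely many eigenvalues of finite algebraic multiplicity. Moreover, if $\bP$ is the sum of their Riesz projections, there is an $\omega_0>0$ such that
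\begin{equation}\label{decay}
\|\bS(s)(\bI-\bP)\bff\|_k\lesssim\ee^{-\omega_0s}\|\bff\|_k\,.
\end{equation}

\begin{lemma}\label{smooth}
The range of $\bP$ consists of smooth functions on $\overline{\BB_R}$.
\end{lemma}

\begin{proof}
Let $\bP'$ be the corresponding projection on $\HH^{k'}$, where $k'>k$, and let $\bff\in\HH^{k'}$. Then $\bP'\bff$ is a sum of generalized eigenvectors with $\Re\lambda\geq0$, so it lies in $\ran\bP$. The orbit of $(\bI-\bP')\bff$ tends to zero, so this vector lies in $\ker\bP$. Thus $\bP\bff=\bP'\bff$. Since $\HH^{k'}$ is dense in $\HH^k$ and $\ran\bP$ is finite dimensional, we get $\ran\bP\subset\HH^{k'}$.
\end{proof}

\subsection{The mode stability problem}
Put $V=U_*w$. This is a vector field tangent to $\Sph^3$ along $U_*$. Let $\Pi$ be the orthogonal projection onto the tangent space at $U_*$. Linearizing \eqref{extr}, we see that $\Box w+[A^{*\mu},\pd_\mu w]=0$ is equivalent to
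\begin{equation}\label{Jacobi}
\Pi\,\Box V+\langle\pd^\mu U_*,\pd_\mu U_*\rangle V=0\,.
\end{equation}
In the backward light cone $r\leq\tau$, a \emph{mode solution} is a solution of the form $V=\tau^{-\lambda}v(\xi)$, where $\xi=x/\tau$ and $v$ is smooth on $\overline{\BB_1}$. Its equation is
\begin{equation}\label{mode}
\mathcal J_\lambda v\coloneqq\Pi\big(\Delta v-(\xi\cdot\nabla+\lambda)(\xi\cdot\nabla+\lambda+1)v\big)+c_*(\xi)v=0\,,
\end{equation}
with $c_*=\tau^2\langle\pd^\mu U_*,\pd_\mu U_*\rangle$.

The symmetries produce mode solutions. Put $e=-\sin\psi_*+n\cos\psi_*$ and $a^\perp=a-(a\cdot n)n$ for $a\in\RR^3$. Translations give the modes $z^\mu\pd_\mu U_*$ with $\lambda=1$. Rotations of the target and Lorentz boosts give the modes
\begin{equation}\label{zero}
\begin{aligned}
\tfrac12(aU_*-U_*a)&=\sin\psi_*\;a\times n\,,\\
\tfrac12(bU_*+U_*b)&=\cos\psi_*\;b^\perp+(b\cdot n)e\,,\\
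\big(\tau\,c\cdot\nabla_x+(c\cdot x)\pd_\tau\big)U_*&=(1+\cos\psi_*)\,c^\perp+2\cos\psi_*\,(c\cdot n)e
\end{aligned}
\end{equation}
with $\lambda=0$, where $a,b,c\in\RR^3$. Spatial rotations reproduce the first family, and scaling leaves $U_*$ invariant. We call all these solutions \emph{symmetry modes}. They are smooth away from $(1,0)$.

\begin{theorem}[Weissenbacher, Koch, Donninger \cite{WKD}]\label{WKD}
Every mode solution with $\Re\lambda\geq0$ is a complex linear combination of symmetry modes. In particular, it vanishes unless $\lambda\in\{0,1\}$.
\end{theorem}

\subsection{Properties of the spectral projection}
It remains to pass from the light cone to $\BB_R$ and to exclude Jordan blocks. The latter is needed in any nonlinear stability proof for $U_*$, such as \cite{DM}. We give a short direct argument.

\begin{proposition}\label{projection}
The space $\ran\bP$ has dimension $13$. It consists of the vectors $\mathbf w(0)$ for which $U_*w$ is a linear combination of symmetry modes. Consequently, $\bS$ extends to a group on $\ran\bP$, and $\|\bS(s)\bP\bff\|_k\lesssim\|\bff\|_k$ for $s\leq0$.
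\end{proposition}

\begin{proof}
We first record boundary values. Write $\xi=\rho n$ and $\tau=1$. At $\rho=1$ we have $\psi_*=\frac\pi2$ and $\pd_\rho\psi_*=\pd_t\psi_*=1$, and $\pd_\rho e=-U_*$ is normal. The translation mode with parameter $z=(z^0,\vec z\,)$ has the boundary value
\begin{equation}\label{bv1}
v=(z^0+\vec z\cdot n)e+\vec z^{\,\perp}\,.
\end{equation}
The sum of the modes \eqref{zero} has the boundary values
\begin{equation}\label{bv0}
v=a\times n+c^\perp+(b\cdot n)e\,,\qquad\Pi\,\pd_\rho v=-(b+c)^\perp-2(c\cdot n)e\,.
\end{equation}
In both cases $v$ vanishes identically on $\Sph^2$ only if all parameters vanish. So the symmetry modes span a space of dimension $4+9=13$, and they define eigenvectors of $\bL$.

\smallskip
\emph{Eigenvectors.} Let $\bL\bff=\lambda\bff$ with $\Re\lambda\geq0$. By Lemma~\ref{smooth}, $w\circ\eta=\ee^{\lambda s}f_1(y)$ defines a smooth solution of the linearized equation. The light cone corresponds to $|y|\leq\frac12$, and there $U_*w$ is a mode solution. By Theorem~\ref{WKD}, after subtracting a symmetry mode with the same $\lambda$, we may assume that $\bff$ vanishes on $\BB_{1/2}$. Part (3) of Proposition~\ref{semigroup} then shows that $\bS(s)\bff=\ee^{\lambda s}\bff$ tends to zero. Hence $\bff=0$.

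\smallskip
\emph{Generalized eigenvectors.} Suppose that $(\bL-\lambda)\mathbf g=\bff$, where $\lambda\in\{0,1\}$ and $\bff\neq0$ is an eigenvector. Taking real or imaginary parts, we may assume that $\bff$ and $\mathbf g$ are real. Both are smooth, and $\bS(s)\mathbf g=\ee^{\lambda s}(\mathbf g+s\bff)$. In the light cone, $s+\log\tau$ is a smooth function of $\xi$. So we obtain a solution $\tau^{-\lambda}(u(\xi)-v(\xi)\log\tau)$ of Eq.~\eqref{Jacobi}, where $u$ is a smooth tangent field on $\overline{\BB_1}$ and $v\neq0$ is the profile of a symmetry mode. Differentiating the operator in \eqref{mode} with respect to $\lambda$ shows that
\begin{equation}\label{chain}
\mathcal J_\lambda u=\Pi(2\xi\cdot\nabla+2\lambda+1)v\,.
\end{equation}

\emph{Case $\lambda=1$.} We have $\mathcal J_1=\Pi\,\pd_i(\delta_{ij}-\xi_i\xi_j)\pd_j+c_*-2$. This operator is symmetric on smooth tangent fields over $\overline{\BB_1}$, because $(\delta_{ij}-\xi_i\xi_j)\xi_j=0$ on the boundary. Thus
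\[
0=\int_{\BB_1}\langle v,\mathcal J_1u\rangle=\int_{\BB_1}\operatorname{div}\big(\xi|v|^2\big)=\int_{\Sph^2}|v|^2\,,
\]
which contradicts \eqref{bv1}.

\emph{Case $\lambda=0$.} We have
\[
\mathcal J_0=\Pi\Big((1-\rho^2)\big(\pd_\rho^2+\tfrac2\rho\pd_\rho\big)+\rho^{-2}\Delta_{\Sph^2}\Big)+c_*\,.
\]
At $\rho=1$ this reduces to $\Pi\Delta_{\Sph^2}+c_*$. The reduced operator is symmetric on tangent fields over $\Sph^2$ and annihilates the boundary values of all modes \eqref{zero}. By \eqref{chain}, the field $\Pi(2\pd_\rho v+v)$ is therefore orthogonal in $L^2(\Sph^2)$ to these boundary values. But by \eqref{bv0},
\[
\Pi(2\pd_\rho v+v)=a\times n-(2b+c)^\perp+\big((b-4c)\cdot n\big)e
\]
is itself such a boundary value. So it vanishes, which means $a=0$, $c=-2b$ and $b=4c$. Hence $v=0$, a contradiction.

\smallskip
It follows that $\bL$ is diagonalizable on $\ran\bP$ with eigenvalues $0$ and $1$, and this implies the bound.
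\end{proof}

The projection $\bP$ commutes with complex conjugation. From now on we return to real-valued functions.

\section{Stability analysis of the nonlinear evolution}
We fix $0<\omega<\min\{\omega_0,1\}$. We also fix $s_0\geq0$ with $\ee^{-s_0}(R+h(R))\leq2$, so that
\begin{equation}\label{inside}
\mathcal X_{s_0}\subset\{t\geq\sqrt2-1,\ t+|x|\leq3\}\,.
\end{equation}

\begin{lemma}\label{Lip}
Let $\Theta=(\Phi,\Psi)$ and $\Theta'=(\Phi',\Psi')$ lie in a sufficiently small ball about $0$ in $\HH^k\times\HH^k$. Then $\bN_1(0)=\bN_2(0)=0$, $\|\bN_3(\Theta)\|_k\lesssim1$, and
\begin{align*}
\|\bN_1(\Theta)-\bN_1(\Theta')\|_k&\lesssim(\|\Theta\|_k+\|\Theta'\|_k)\|\Phi-\Phi'\|_k+\|\Psi-\Psi'\|_k\,,\\
\|\bN_2(\Psi)-\bN_2(\Psi')\|_k&\lesssim(\|\Psi\|_k+\|\Psi'\|_k)\|\Psi-\Psi'\|_k\,,\\
\|\bN_3(\Theta)-\bN_3(\Theta')\|_k&\lesssim\|\Theta-\Theta'\|_k\,.
\end{align*}
\end{lemma}

\begin{proof}
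The nonlinearities have to be estimated in $H^{k-1}(\BB_R)$, and their arguments belong to this space. It is an algebra, and composition with smooth functions is locally Lipschitz on it. The bounds now follow from the structure of \eqref{pert}. Indeed, the terms with $Q_1$ and $Q_2$ vanish quadratically in $\Phi$, those with $Q_3$ and $Q_4$ are linear in $\Psi$, and $\mathcal Y$ has only quadratic and cubic terms.
\end{proof}

\subsection{Nonlinear evolution with a correction term}
Let $\XX$ be the Banach space of continuous maps $\Phi:[s_0,\infty)\to\HH^k$ for which the norm $\|\Phi\|_\XX=\sup_{s\geq s_0}\ee^{\omega s}\|\Phi(s)\|_k$ is finite. We use the Lyapunov-Perron method as in \cite{BDS,DO1}. The new feature is that $\Psi$ enters the first equation linearly.

\begin{proposition}\label{LP}
Let $\Phi_0,\Psi_0\in\HH^k$, and suppose that $\|\Phi_0\|_k+\|\Psi_0\|_k+m^2$ is sufficiently small. Then there is a vector $\mathbf C\in\ran\bP$, depending continuously on $(\Phi_0,\Psi_0)$, such that \eqref{HSC} has a solution $(\Phi,\Psi)\in\XX\times\XX$ in the Duhamel sense with data $(\Phi_0-\mathbf C,\Psi_0)$ at $s=s_0$. Moreover,
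\begin{align}
\|\Phi\|_\XX&\lesssim\|\Phi_0\|_k+\|\Psi_0\|_k+m^2\,,\label{b1}\\
\sup_{s\geq s_0}\ee^s\|\Psi(s)\|_k&\lesssim\|\Psi_0\|_k+m^2\,,\label{b2}\\
\|\mathbf C-\bP\Phi_0\|_k&\lesssim\|\Phi_0\|_k^2+\|\Psi_0\|_k+m^2\,.\label{b3}
\end{align}
\end{proposition}

\begin{proof}
For $\Theta=(\Phi,\Psi)$ we define
\begin{align*}
\mathbf K_1(\Theta)(s)&=\bS(s-s_0)(\bI-\bP)\Phi_0+\int_{s_0}^s\bS(s-s')(\bI-\bP)\bN_1\dd s'-\int_s^\infty\bS(s-s')\bP\bN_1\dd s'\,,\\
\mathbf K_2(\Theta)(s)&=\ee^{s_0-s}\bS_0(s-s_0)\Psi_0+\int_{s_0}^s\ee^{s'-s}\bS_0(s-s')\big(\bN_2+m^2\ee^{-2s'}\bN_3\big)\dd s'\,,
\end{align*}
where the nonlinearities are evaluated at $\Theta(s')$. By \eqref{decay}, Propositions~\ref{semigroup} and \ref{projection}, and the choice of $\omega$, all three integral operators are bounded on $\XX$. Hence, on a ball of small radius $\varepsilon$ in $\XX\times\XX$, Lemma~\ref{Lip} gives
\begin{align*}
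\|\mathbf K_1(\Theta)-\mathbf K_1(\Theta')\|_\XX&\leq C\varepsilon\|\Phi-\Phi'\|_\XX+C\|\Psi-\Psi'\|_\XX\,,\\
\|\mathbf K_2(\Theta)-\mathbf K_2(\Theta')\|_\XX&\leq C(\varepsilon+m^2)\|\Theta-\Theta'\|_\XX\,.
\end{align*}
For small $\varepsilon$ and $m$, the map $(\mathbf K_1,\mathbf K_2)$ therefore has Lipschitz constant at most $\frac12$ with respect to the norm $\|\Phi\|_\XX+4C\|\Psi\|_\XX$. Its value at $0$ has size $O(\|\Phi_0\|_k+\|\Psi_0\|_k+m^2)$. So it has a fixed point, which obeys $\|\Theta\|_\XX\lesssim\|\Phi_0\|_k+\|\Psi_0\|_k+m^2$ and depends continuously on the data. This proves \eqref{b1}. From $\Psi=\mathbf K_2(\Theta)$ we get
\[
\ee^s\|\Psi(s)\|_k\lesssim\|\Psi_0\|_k+m^2+\int_{s_0}^s\ee^{-\omega s'}\,\ee^{s'}\|\Psi(s')\|_k\dd s'\,,
\]
and Gr\"onwall's inequality yields \eqref{b2}. Finally, put
\[
\mathbf C=\bP\Phi_0+\int_{s_0}^\infty\bS(s_0-s')\bP\bN_1(\Theta(s'))\dd s'\,.
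\]
Then $\Phi=\mathbf K_1(\Theta)$ is Duhamel's formula with data $\Phi_0-\mathbf C$. The integral is bounded by $\|\Phi\|_\XX^2+\|\Psi\|_\XX$, up to a constant, which gives \eqref{b3}.
\end{proof}

\subsection{Preparation of hyperboloidal initial data}
We begin with a localized version of $U_*$.

\begin{lemma}\label{Ubar}
There is a smooth wave map $\bar U$ on $\{0\leq t<1+|x|\}$ with
\[
\bar U=U_0\,,\qquad\pd_t\bar U\,\bar U^{-1}=\frac{2\chi(r)x}{1+r^2}=-\mathbf i_i\,\pd_i\sigma\qquad\text{at }t=0\,.
\]
It equals $U_*$ where $t+|x|\leq4$, and it equals $-1$ where $|x|\geq5+t$.
\end{lemma}

\begin{proof}
We seek $\bar U=\cos\psi+n\sin\psi$ with data $(\psi_0,\chi\pd_t\psi_*)$. These agree with the data of $\psi_*$ for $r\leq4$. The function $u=r\psi$ has to solve
\[
\pd_t^2u-\pd_r^2u=-r^{-1}\sin(2u/r)\,.
\]
On a region $\{t\geq t_0,\ r\geq r_0+t-t_0\}$ with $r_0>0$, the right-hand side is globally Lipschitz in $u$. So smooth data at $t=t_0$ give a smooth solution on the entire region. The choice $(t_0,r_0)=(0,1)$ yields a solution on $\{r\geq1+t\}$, which agrees with $\psi_*$ where $t+r\leq4$. Together with $\psi_*$ it covers $\{0\leq t\leq1\}$ except for the point $(1,0)$. Now take $t_0=1$ and let $r_0\to0$. The last two assertions follow from finite speed of propagation.
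\end{proof}

Choose a smooth function $\zeta$ with $0\leq\zeta'\leq1$ such that $\zeta(t)=t$ for $t\leq T_1+1$ and $\zeta$ is constant for $t\geq T_1+2$. Put
\[
H=\zeta\circ H_{s_0+1}\,,\qquad\mathcal K=\{(t,x)\mid0\leq t\leq H(x)\}\,.
\]
Then $\sqrt2-1\leq H(x)<1+|x|$ and $\sup|\nabla H|<1$, and $H$ is constant for large $|x|$. By \eqref{inside} and \eqref{Hs}, the hyperboloid $\Sigma_{s_0}$ lies in the interior of $\mathcal K$. We set $K=k+3$.

\begin{lemma}\label{local}
Let $m,f,g,\delta$ be as in Theorem~\ref{main}, with $\delta$ sufficiently small. Then \eqref{red} has a smooth solution $(\bar U\ee^w,B)$ on $\mathcal K$ with
\[
\|w\|_{C^k(\mathcal K)}+\|B\|_{C^k(\mathcal K)}\lesssim\delta\,.
\]
At $t=0$ we have $\pd^\mu B_\mu=0$, and the field $A$ given by \eqref{Stueck} takes the prescribed data and satisfies \eqref{Gauss}.
\end{lemma}

\begin{proof}
Put $\bar A_0=\bar U^{-1}\pd_t\bar U$ at $t=0$. By Lemma~\ref{Ubar},
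\[
\pd_i\bar E_i+[\bar A_i,\bar E_i]=U_0^{-1}(\mathbf i_i\,\pd_i\sigma)U_0=-\bar A_0\,.
\]
Define $A_0$ by \eqref{Gauss}. The factor $m^2$ cancels, so $\|A_0-\bar A_0\|_{H^{K-1}}\lesssim\delta$. At $t=0$ we prescribe $w=\pd_tw=0$ and
\[
B_\mu=U_0(A_\mu-\bar A_\mu)U_0^{-1}\,,\qquad\pd_tB_0=\pd_iB_i\,,\qquad\pd_tB_i=U_0E_iU_0^{-1}+\pd_iB_0-[B_0,B_i]\,.
\]
Then \eqref{Stueck} reproduces $A_\mu$ and $E_i$, and $\pd^\mu B_\mu=0$. These data have size $O(\delta)$ in $H^{k+2}\times H^{k+1}$.

The system \eqref{pert} with background $\bar U$ is a semilinear wave equation for $(w,B)$. Its coefficients are bounded on $\mathcal K$ together with all their derivatives. Its only inhomogeneous term is $m^2\pd\bar U\,\bar U^{-1}$, which has compact support in $\mathcal K$. The region $\mathcal K$ is foliated by the uniformly spacelike surfaces $t=\vartheta H(x)$ with $0\leq\vartheta\leq1$. By Cauchy stability of the zero solution, the solution exists on $\mathcal K$ for small $\delta$, and it has size $O(\delta)$ in $H^{k+2}\times H^{k+1}$ on each surface. Sobolev embedding and the equation give the $C^k$-bound.
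\end{proof}

For $\theta=(z,a,b,c)\in\RR^4\times\RR^9$, let $\Lambda_c$ be the boost generated by the vector field in the last line of \eqref{zero}. Put
\[
\gamma_\theta(X)=(1,0)+z+\Lambda_c(X-(1,0))\,,\qquad p_1=\ee^{(a+b)/2}\,,\qquad p_2=\ee^{(b-a)/2}\,.
\]
Let $(U^\theta,B^\theta)$ be the image under \eqref{symm} of the solution from Lemma~\ref{local}. For small $\theta$ it is defined in a neighbourhood of $\Sigma_{s_0}$, and there we write $U^\theta=U_*\ee^{w^\theta}$. The initial data for \eqref{HSC} are
\[
\Phi_0(\theta)=\mathbf w^\theta(s_0)\,,\qquad\Psi_0(\theta)=\ee^{-s_0}\mathbf B^\theta(s_0)\,.
\]

\begin{lemma}\label{data}
For small $\theta$, the data $\Phi_0(\theta)$ and $\Psi_0(\theta)$ are smooth on $\overline{\BB_R}$ and depend continuously on $\theta$ in $\HH^k$. There is a linear isomorphism $\mathbf F:\RR^{13}\to\ran\bP$, independent of $m,f,g$, such that
\[
\|\Phi_0(\theta)-\mathbf F\theta\|_k\lesssim|\theta|^2+\delta\,,\qquad\|\Psi_0(\theta)\|_k\lesssim\delta\,.
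\]
\end{lemma}

\begin{proof}
Smoothness and continuity hold because $(U,B)$ is smooth on $\mathcal K$. By Lemma~\ref{local}, replacing $(U,B)$ by $(\bar U,0)$ changes the data by $O(\delta)$ in $\HH^k$. By \eqref{inside}, we have $\bar U=U_*$ near $\Sigma_{s_0}$. The derivative of $p_1(U_*\circ\gamma_\theta)p_2$ at $\theta=0$ is the symmetry mode with parameters $(z,a,b,c)$. So the claim follows from Taylor's formula and Proposition~\ref{projection}.
\end{proof}

\subsection{Hyperboloidal evolution}
\begin{proposition}\label{hyp}
If $\delta$ is sufficiently small, there is a $\theta$ with $|\theta|\lesssim\delta$ such that \eqref{red} has a smooth solution $(U_*\ee^w,B)$ on $\mathcal X_{s_0}$ with the same Cauchy data on $\Sigma_{s_0}$ as $(U^\theta,B^\theta)$. On $\Sigma_s$, $s\geq s_0$, it satisfies
\begin{equation}\label{point}
|w|+\ee^{-s}|\pd w|\lesssim\delta\ee^{-\omega s}\,,\qquad|B|\lesssim\delta\,,\qquad|\pd B|\lesssim\delta(1+s)\,.
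\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{LP} to $(\Phi_0(\theta),\Psi_0(\theta))$. By \eqref{b3} and Lemma~\ref{data},
\[
\mathbf F^{-1}\mathbf C=\theta-\varrho(\theta)\,,\qquad|\varrho(\theta)|\leq C(|\theta|^2+\delta)\,,
\]
with a continuous map $\varrho$. If $4C^2\delta\leq1$, then $\varrho$ maps the ball $\{|\theta|\leq2C\delta\}$ into itself. Brouwer's theorem gives a fixed point $\theta$, and for this $\theta$ we have $\mathbf C=0$.

So $(\Phi,\Psi)$ solves \eqref{HSC} with the smooth data $(\Phi_0(\theta),\Psi_0(\theta))$. For $k'>k$, the Moser estimates bound the nonlinearities in $\HH^{k'}$ by a constant multiple of $1+\|\Theta\|_{k'}$ as long as $\|\Theta\|_k$ is small. Duhamel's formula in $\HH^{k'}$ and Gr\"onwall's inequality show that $\Theta(s)\in\HH^{k'}$ for all $s$. Regularity in $s$ follows from the equation. We thus obtain a smooth solution of \eqref{red}. By \eqref{b1} and \eqref{b2},
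\begin{equation}\label{Hk}
\|\mathbf w(s)\|_k\lesssim\delta\ee^{-\omega s}\,,\qquad\|\mathbf B(s)\|_k\lesssim\delta\,,
\end{equation}
and Sobolev embedding gives the first two bounds in \eqref{point}.

For the last bound, put $Z=\pd B$. Differentiating the second line of \eqref{red} expresses $\Box Z$ as a sum of terms of the types
\[
B\,\pd Z\,,\qquad Z\,Z\,,\qquad B\,B\,Z\,,\qquad m^2Z\,,\qquad m^2\pd(\pd U\,U^{-1})\,.
\]
We compose with $\eta$ and estimate in the algebra $H^{k-2}(\BB_R)$. By \eqref{Hk} and \eqref{chain2}, the norm of $B$ is $O(\delta)$, the norm of $Z$ is $O(\delta\ee^s)$, and the norm of $\pd Z$ is $O(\ee^s\|\mathbf Z(s)\|_{k-1})$. The norm of $\pd(\pd U\,U^{-1})$ is $O(\ee^{2s})$, where we use \eqref{HSC} to bound $\pd_s\Phi$ in $\HH^{k-1}$. Therefore
\[
\ee^{-2s}\|(\Box Z)\circ\eta\|_{H^{k-2}(\BB_R)}\lesssim\delta\ee^{-s}\|\mathbf Z(s)\|_{k-1}+m^2\,.
\]
Also $\|\mathbf Z(s_0)\|_{k-1}\lesssim\delta$ by Lemma~\ref{local}. Since $\bS_0$ is bounded on $\HH^{k-1}$, Duhamel's formula and Gr\"onwall's inequality give $\|\mathbf Z(s)\|_{k-1}\lesssim\delta(1+s)$.
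\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem~\ref{main}]
Take $\theta$ from Proposition~\ref{hyp}. Put $\gamma=\gamma_\theta$, $\Lambda=\Lambda_c$, $(T,x_0)=\gamma(1,0)$ and $p=p_2$.

(1) Undoing the symmetry \eqref{symm} yields a solution of \eqref{red} on $\gamma\mathcal X_{s_0}$. On $\gamma\Sigma_{s_0}$ it has the same data as the solution from Lemma~\ref{local}. For a point of $\mathcal K\cap\gamma\mathcal X_{s_0}$, the part of its backward light cone above $\gamma\Sigma_{s_0}$ lies in both sets. So the two solutions agree on the intersection. Since $\gamma\Sigma_{s_0}$ lies in the interior of $\mathcal K$, they define a smooth solution on $\mathcal K\cup\gamma\mathcal X_{s_0}$.

We claim that this set contains $\Omega$. Let $X=(t,x)\in\Omega$ and write $\gamma^{-1}X=(t',x')$. As $\kappa<\kappa'$ and $\Lambda$ is close to the identity, we have $t'<1+\kappa'|x'|$. Hence $\gamma^{-1}X=\eta(s,y)$ with $|y|<R$. If $s\geq s_0$, then $X\in\gamma\mathcal X_{s_0}$. Now let $s<s_0$, so that $t'<H_{s_0}(x')$. If $H_{s_0+1}(x)\geq T_1$, then $t\leq T_1\leq H(x)$. Otherwise $X$ lies in a fixed compact set, and by \eqref{Hs}
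\[
t\leq H_{s_0}(x)+O(\delta)\leq H_{s_0+1}(x)=H(x)\,.
\]
In both cases $X\in\mathcal K$, which proves the claim.

By Lemmas~\ref{reduction} and \ref{local}, formula \eqref{Stueck} defines a smooth solution of Eq.~\eqref{MYM} in $\Omega$ with the prescribed data. It is unique because it solves \eqref{waveA} and $\Omega$ lies in the domain of dependence of $\{t=0\}$.

(2) In the notation above, $d\simeq\ee^{-s}$. So $s\geq s_0$ whenever $d\leq d_0$, for a small constant $d_0<\frac12$. On $\mathcal X_{s_0}$, formulas \eqref{Stueck} and \eqref{MC} give
\[
p^{-1}(\gamma^*A)p=\ee^{-\ad w}A^*+M(w)\pd w+U^{-1}BU=A^*+O\big(\delta\ee^{(1-\omega)s}\big)\,,
\]
where $(U,B)=(U_*\ee^w,B)$ is the solution from Proposition~\ref{hyp} and we used \eqref{point}. In the same way, $|F|\lesssim|\pd B|+|B|^2\lesssim\delta(1+s)$. These are the asserted bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
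If $\mathfrak g$ is abelian, Eq.~\eqref{MYM} is the linear Proca equation and all smooth solutions are global. Otherwise $\mathfrak g$ contains a subalgebra isomorphic to $\mathfrak{su}(2)$, and solutions with values in this subalgebra solve Eq.~\eqref{MYM} for $\mathfrak g$. So it suffices to treat $\mathfrak{su}(2)$.

Let $A$ be the solution from Theorem~\ref{main} with a small mass $m_1$ and $f=g=0$. Its data are compactly supported and have $F_{ij}=0$, so its energy is $O(m_1^2)$. With $\ell=m/m_1$, the field $\ell A(\ell t,\ell x)$ solves Eq.~\eqref{MYM} with mass $m$. It blows up at time $T/\ell=O(m_1/m)$, and its energy is $O(\ell m_1^2)=O(mm_1)$. Now let $m_1\to0$. For each fixed $m_1$ with $m_1^2<\delta_0$, Theorem~\ref{main} also covers a neighbourhood of the data, and scaling is an isomorphism of $H^K\times H^K$.
\end{proof}

\appendix
\section{Geometry of hyperboloidal similarity coordinates}\label{app}
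The following elementary facts can be found in \cite{BDS,DO1}. We have $|\nabla h|<1$ and
\[
\varpi(y)\coloneqq y\cdot\nabla h(y)-h(y)=2-\frac{2}{\sqrt{2+|y|^2}}\geq2-\sqrt2\,.
\]
The map $\eta$ is a diffeomorphism from $\RR\times\RR^3$ onto $\{t<1+|x|\}$, and its Jacobian is $\ee^{-4s}\varpi$. Since $\varpi>0$, the quotient $h(y)/|y|$ increases strictly with $|y|$. It equals $-1$ at $|y|=\frac12$ and tends to $1$ at infinity. Hence
\[
\eta\big(\RR\times\overline{\BB_{1/2}}\big)=\{|x|\leq1-t\}\setminus\{(1,0)\}\,,\qquad\eta(\RR\times\BB_R)=\{t<1+\kappa'|x|\}\,.
\]
The level sets of $s$ are the spacelike graphs $t=H_s(x)$, where
\begin{equation}\label{Hs}
H_s(x)=1+\ee^{-s}h(\ee^sx)\,,\qquad\pd_sH_s(x)=\ee^{-s}\varpi(\ee^sx)\geq(2-\sqrt2)\ee^{-s}\,.
\end{equation}
Thus $\mathcal X_s=\{H_s(x)\leq t\leq1+\kappa'|x|\}\setminus\{(1,0)\}$. As $|\kappa'|<1$, this set lies in the domain of dependence of $\Sigma_s$.

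The chain rule gives
\begin{equation}\label{chain1}
\pd_s=-\ee^{-s}(h\,\pd_t+y\cdot\nabla_x)\,,\qquad\pd_{y_i}=\ee^{-s}(\pd_{x_i}+\pd_ih\,\pd_t)\,,
\end{equation}
and conversely
\begin{equation}\label{chain2}
\ee^{-s}\pd_t=\frac{\pd_s+y\cdot\nabla_y}{\varpi}\,,\qquad\ee^{-s}\pd_{x_i}=\pd_{y_i}-\frac{\pd_ih}{\varpi}(\pd_s+y\cdot\nabla_y)\,.
\end{equation}
It follows that
\begin{equation}\label{box}
\ee^{-2s}\Box=-\frac{1-|\nabla h|^2}{\varpi^2}\,\pd_s^2+\mathcal D_1\pd_s+\mathcal D_2\,,
\end{equation}
where $\mathcal D_l$ is a differential operator of order $l$ in $y$ whose coefficients are smooth and independent of $s$.

\end{document}
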